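# The symmetric and alternating groups are efficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$ we give explicit presentations with two generators and three relations for the symmetric group $S_n$, the alternating group $A_n$, its double cover $2.A_n$, and the braid group $B_n$. For $S_n$ and $A_n$ this is optimal, and it shows that all symmetric and alternating groups are efficient. We also obtain presentations of mapping class groups in which the numbers of generators and relations are bounded independently of the genus.

## 1. Introduction

Every finite presentation $\langle X\mid R\rangle$ of a finite group $G$ satisfies Schur's inequality
$$|R|-|X|\ \ge\ d(H_2(G;\mathbb Z)),$$
where $d$ denotes the minimal number of generators. The group is *efficient* if some presentation attains equality. For $n\ge4$ the Schur multipliers of $S_n$ and $A_n$ are nontrivial and cyclic [Sc], so these groups need at least two generators and three relations. Whether they are efficient has been an open problem.

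### Previous results

- The classical two-generator presentations of $S_n$ (Moore [Mo]) and $B_n$ (Artin [Ar]) have a number of relations linear in $n$.
- Presentations of $S_n$ and $A_n$ with boundedly many relations were found by Bray, Conder, Leedham-Green and O'Brien [BCLO] and by Guralnick, Kantor, Kassabov and Lubotzky [GKKL1].
- To my knowledge, the best bounds valid for all $n$ are **3 generators and 7 relations**, or **2 generators and 8 relations** [GKKL3]; see Huxford [Hu] for corrections. For $n=p+2$, with $p$ a prime in suitable congruence classes, 2 generators and 4 relations suffice for $S_n$, $A_n$ and $2.A_n$ [GKKL3, GKKL4].
- The paper [GKKL3] records efficient presentations of $A_n$ for $n\le10$. It asks for fewer relations in general, "with the goal of approaching efficiency for alternating groups".
- Even for profinite presentations, the general bound was four relations [GKKL2]. Three were obtained for certain $n=p+2$ in [GKKL4]. That paper notes that the groups $\mathrm{PSL}_2(p)$ form the only infinite family of nonabelian simple groups known to be efficient.

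### New results

Write $[r,s]=rsr^{-1}s^{-1}$. Define words $V_m$ in two letters, for $m\ge3$, by
$$V_3(a,t)=ta^{-1}t^{-1}a^{-1}t,\qquad V_{m+1}(a,t)=[t^{-2}at^2,\,a]\;V_m(tat^{-1},\,a^{-1}t).\tag{1}$$

**Theorem A.** *Let $n\ge5$ and $\epsilon=\pm1$. Put $u_i=t^ia^{\epsilon^i}t^{-i}$ and*
$$G_n^{\epsilon}=\big\langle\, a,t\ \big|\ u_0u_1u_0=u_1u_0u_1,\ \ [u_0,u_2]=1,\ \ [u_{-2},u_1]\,V_{n-2}\big(u_2,(u_0u_1)^{-1}t\big)=1\,\big\rangle .$$
*Then $G_n^{+1}\cong B_n$ and $G_n^{-1}\cong S_n$.*

**Theorem B.** *Let $n\ge5$ and $\eta=(-1)^{n-1}$. Put $x_i=t^ix^{\eta^i}t^{-i}$ and $p=x_0x_1$. For a word $w$ let*
$$H_n(w)=\big\langle\, x,t\ \big|\ x_0x_1x_0=x_1^2,\ \ pwp^{-1}=w^2,\ \ V_{n-2}(x_0x_1^{-1}x_0,\,t)=1\,\big\rangle .$$
*Then $H_n(x_1^{-1}x_2)\cong A_n$ and $H_n(x_1^{-1}x_2^{-2})\cong 2.A_n$.*

**Corollary C.** *All finite symmetric and alternating groups are efficient. For $n\geq 4$, the least number of relations in a presentation of $S_n$ or $A_n$ is exactly three.*

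Let $\Sigma_{g,s}$ and $N_{g,s}$ denote the orientable and nonorientable surfaces of genus $g$ with $s$ boundary components.

**Corollary D.** *For $g\ge3$, the mapping class groups of $\Sigma_{g,1}$ and $\Sigma_{g,0}$ have presentations with 2 generators and at most 10 and 11 relations, respectively. For $g\ge5$, those of $N_{g,1}$ and $N_{g,0}$ have presentations with 4 generators and at most 20 and 22 relations.*

By comparison, Korkmaz's two-generator presentations in the orientable case have $4g+1$ and $4g+2$ relations [Ko]. The nonorientable presentations in [PS, St] have quadratically many.

Wilson [Wi] conjectured that the universal cover of every finite simple group has a presentation with two generators and two relations. Efficiency of $A_n$ is a consequence of that conjecture. We do not prove the conjecture itself for $A_n$: our presentation of $2.A_n$ has one relation too many. We also count only relations, not their lengths. The word $V_m$ is computed by $O(m)$ group operations, but it is long when written out.

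### Method

The starting point is Stukow's simplification [St] of the presentation of the mapping class group of a nonorientable surface. He adjoins $M=a_1\cdots a_{g-1}$, which acts by the shift $Ma_iM^{-1}=a_{i+1}$ and the sign-twisted shift $Mu_iM^{-1}=u_{i+1}^{-1}$. He then factors $M$ into a head and a tail that centralizes $u_1$. This reduces the commutation relations among the $u_i$ at all distances to the one at distance two.

In [St], the centralizing property of the tail comes from other defining relations. Here it is proved inductively. We write each long-distance commutator as a word in a generator and a tail, using successively shorter tails, and multiply all these words into one relator. The commutators already known to be trivial provide an element that centralizes every remaining factor except the first. This forces the first factor to be trivial, and the process repeats. Replacing the shift by the sign-twisted shift then turns $B_n$ into $S_n$ without an extra relation.

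The substitution in (1) corresponds to deleting a point from a permutation domain, a device familiar from Houghton's groups. Relations of the form $(x_ix_j)^2=x_j^3$, like the first relation in Theorem B, were used for $2.A_n$ in [GKKL4, §4]. No proof below uses machine computation.

## 2. Two lemmas

We say that $r$ and $s$ *braid* if $rsr=srs$. In that case
$$(rs)\,r\,(rs)^{-1}=s,\qquad s^{-1}rs=rsr^{-1}.\tag{2}$$
Moreover, conjugation by $rsr$ interchanges $r$ and $s$, and $(rs)^3=(sr)^3$ commutes with both. We say that $r$ *inverts* $g$ if $rgr^{-1}=g^{-1}$.

**Lemma 1.** *Let $g,r,s$ be elements of a group and let $\gamma,\delta\in\{\pm1\}$. Suppose that $r$ conjugates $g$ to $g^\delta$, and that $[r,s]$ conjugates $g$ to $g^\gamma$.*

1. *The element $r$ conjugates $s^{-1}gs$ to $(s^{-1}gs)^{\gamma\delta}$.*
2. *If $\delta=1$ and $g,s$ braid, then $rsr^{-1}=s^\gamma$.*

*Proof.* The element $sr^{-1}s^{-1}=r^{-1}[r,s]$ conjugates $g$ to $g^{\gamma\delta}$. Hence $r^{-1}$, and therefore also $r$, conjugates $s^{-1}gs$ to $(s^{-1}gs)^{\gamma\delta}$. For part 2, use that $s^{-1}gs=gsg^{-1}$ and that $r$ commutes with $g$. ∎

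**Lemma 2.** *If $g$ and $h$ braid and $g^3hg^{-3}=h^4$, then $g^3=h^3=1$.*

*Proof.* Conjugating by $ghg$ gives $h^3gh^{-3}=g^4$. Put $P=g^3$ and $Q=h^3$. The relations $Ph=h^4P$ and $Qg=g^4Q$ can be rewritten as
$$hPh^{-1}=Q^{-1}P,\qquad g^{-1}Qg=PQ.$$
The left sides are equal, because $hgh^{-1}=g^{-1}hg$. Thus $PQP^{-1}=Q^{-1}$.

The hypothesis also gives $PQP^{-1}=Q^4$. So $Q^5=1$, and $P^5=1$ because $P$ is conjugate to $Q$. Hence $Q=P^5QP^{-5}=Q^{-1}$. It follows that $Q=1$, and then $P=1$. ∎

## 3. The long relator

Induction on (1) shows:
$$V_m(a,t)\text{ has exponent sum }1-m\text{ in }a\text{ and exponent sum }1\text{ in }t.\tag{3}$$

For elements $a,t$ of any group, put
$$a_i=t^iat^{-i}\quad(i\in\mathbb Z),\qquad t_j=(a_0a_1\cdots a_{j-1})^{-1}t\quad(j\ge0).$$
Thus $t_0=t$ and $t_{j+1}=a_j^{-1}t_j$.

For $k\ge2$, call the pair $(a,t)$ **$k$-good** if $a_0,a_1$ braid and $[a_0,a_d]=1$ for $2\le d\le k$. Conjugating by powers of $t$, we then see that $a_i,a_{i+1}$ braid for all $i$, and that $a_i,a_j$ commute whenever $2\le|i-j|\le k$.

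**Lemma 3.** *Let $(a,t)$ be $k$-good. Then:*

1. *$t_ja_jt_j^{-1}=a_{j+1}$ for $0\le j\le k-1$.*
2. *$t_j^{-2}a_jt_j^2=a_{-2}$ for $0\le j\le k-1$.*
3. *Both $a_k$ and $t_k$ commute with $a_{k-2}$.*
4. *$V_3(a_{k-1},t_{k-1})=t_{k+1}$, and for $m\ge3$,*
$$V_{m+1}(a_{k-1},t_{k-1})=[a_{-2},a_{k-1}]\,V_m(a_k,t_k).$$

*Proof.* For part 1, we have $ta_jt^{-1}=a_{j+1}$, and $a_{j+1}$ commutes with $a_0,\dots,a_{j-1}$.

Part 2 holds for $j=0$ by definition. For $j\le k-2$, part 1 gives
$$t_{j+1}^2=a_j^{-1}t_ja_j^{-1}t_j=(a_{j+1}a_j)^{-1}t_j^2 .$$
Hence, by (2),
$$t_{j+1}^{-2}a_{j+1}t_{j+1}^2=t_j^{-2}(a_{j+1}a_j)\,a_{j+1}\,(a_{j+1}a_j)^{-1}t_j^2=t_j^{-2}a_jt_j^2 ,$$
and part 2 follows by induction.

In part 3, the claim for $a_k$ is immediate. The element $a_{k-2}a_{k-1}$ conjugates $a_{k-2}$ to $a_{k-1}$, which commutes with $a_0,\dots,a_{k-3}$. So $a_0\cdots a_{k-1}$ and $t$ both conjugate $a_{k-2}$ to $a_{k-1}$. This proves the claim for $t_k$.

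For part 4, substitute parts 1 and 2, with $j=k-1$, into (1). ∎

Let $\sigma_0,\dots,\sigma_{n-2}$ be the Artin generators of $B_n$. The defining relations say that consecutive generators braid and all other pairs commute. The element $M=\sigma_0\cdots\sigma_{n-2}$ satisfies $M\sigma_iM^{-1}=\sigma_{i+1}$ for $0\le i\le n-3$. In particular, $\sigma_0$ and $M$ generate $B_n$.

**Proposition 4.** *Let $n\ge4$ and let $(a,t)$ be a 2-good pair in a group $G$. The following are equivalent.*

- *(a) $V_{n-1}(a_1,t_1)=1$.*
- *(b) The pair $(a,t)$ is $(n-2)$-good and $t=a_0a_1\cdots a_{n-2}$.*
- *(c) There is a homomorphism $B_n\to G$ with $\sigma_0\mapsto a$ and $M\mapsto t$.*

*Proof.* Conditions (b) and (c) are equivalent by the preceding paragraph, the homomorphism being $\sigma_i\mapsto a_i$.

Put $W_k=V_{n-k+1}(a_{k-1},t_{k-1})$ for $2\le k\le n-2$, so that (a) says $W_2=1$. By Lemma 3(4),
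$$W_k=[a_{-2},a_{k-1}]\,W_{k+1}\qquad\text{if the pair is $k$-good and }k<n-2,\tag{4}$$
$$W_{n-2}=t_{n-1}\qquad\text{if the pair is $(n-2)$-good.}\tag{5}$$
If (b) holds, all the commutators in (4) are trivial, so $W_2=t_{n-1}=1$.

Now assume (a). We show by induction on $k$, for $2\le k\le n-2$, that the pair is $k$-good and $W_k=1$. This is given for $k=2$. Suppose it holds for some $k<n-2$.

The element $W_{k+1}$ is a word in $a_k$ and $t_k$, so it commutes with $a_{k-2}$ by Lemma 3(3). By (4), $[a_{-2},a_{k-1}]=W_{k+1}^{-1}$, so this commutator also commutes with $a_{k-2}$. Since the pair is $k$-good, $a_{-2}$ commutes with $a_{k-2}$, and $a_{k-2},a_{k-1}$ braid. Apply Lemma 1(2) with
$$g=a_{k-2},\qquad r=a_{-2},\qquad s=a_{k-1},\qquad\gamma=1.$$
It gives $[a_{-2},a_{k-1}]=1$. These indices differ by $k+1$, so the pair is $(k+1)$-good. By (4), $W_{k+1}=1$. This completes the induction.

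Finally, (5) gives $t_{n-1}=1$, which proves (b). ∎

## 4. Proof of Theorem A

**The case $\epsilon=+1$.** Here $u_i=a_i$. The first two relations say that $(a,t)$ is 2-good. Given this, Lemma 3(4) identifies the third relator with $V_{n-1}(a_1,t_1)$.

Proposition 4, applied in $G_n^{+1}$, gives a homomorphism $B_n\to G_n^{+1}$ with $\sigma_0\mapsto a$ and $M\mapsto t$. Applied in $B_n$, it shows that $(\sigma_0,M)$ satisfies the three relations, which gives the inverse homomorphism.

**The case $\epsilon=-1$.** Now $tu_it^{-1}=u_{i+1}^{-1}$. Braiding and commuting are both preserved when the two elements are replaced by their inverses. Hence, for all $i\in\mathbb Z$, the elements $u_i,u_{i+1}$ braid and $u_i,u_{i+2}$ commute.

By (2), $(u_0u_1)^{-1}t$ inverts $u_0$, whereas $u_2$ centralizes $u_0$. By (3), the element $V_{n-2}(u_2,(u_0u_1)^{-1}t)$ therefore inverts $u_0$. The third relation then shows that $[u_{-2},u_1]$ inverts $u_0$. Lemma 1(2), with $g=u_0$, $r=u_{-2}$, $s=u_1$ and $\gamma=-1$, shows that $u_{-2}$ inverts $u_1$.

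On the other hand, $u_{-1}$ centralizes $u_1$. So in the equation
$$u_{-2}u_{-1}u_{-2}=u_{-1}u_{-2}u_{-1}$$
the left side centralizes $u_1$ and the right side inverts it. Thus $u_1^2=1$, and so $a^2=1$ in $G_n^{-1}$.

The presentations for the two values of $\epsilon$ coincide modulo $a^2=1$. Therefore
$$G_n^{-1}\cong G_n^{+1}/\langle\!\langle a^2\rangle\!\rangle\cong B_n/\langle\!\langle\sigma_0^2\rangle\!\rangle\cong S_n.\qquad∎$$

## 5. Proof of Theorem B

Put $N=n-2$, and let $A_n$ act on $\{\alpha,\beta,0,1,\dots,N-1\}$. Permutations are composed from right to left. Put
$$\xi_i=(\alpha\ \beta\ i),\qquad \tau_i=(\alpha\ \beta)(i\ \ i{+}1)=\xi_i\xi_{i+1}^{-1}\xi_i .$$
We use two classical presentations; see [CM, §6.3].

- **Carmichael.** The group $A_5$ is presented on $\xi_0,\xi_1,\xi_2$ by the relations $\xi_i^3=1$ and $(\xi_i\xi_j)^2=1$ for $i<j$.
- **Moore.** The group $A_n$ has a presentation on generators $y_1,\dots,y_{n-2}$ with relations $y_1^3=1$, $y_i^2=1$ for $i\ge2$, $(y_iy_{i+1})^3=1$, and $(y_iy_j)^2=1$ for $j>i+1$.

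We first record what follows from the relation $x_0x_1x_0=x_1^2$ alone. We have $tx_it^{-1}=x_{i+1}^{\eta}$. Conjugating the relation by $t$, and inverting it if $\eta=-1$, gives $x_1x_2x_1=x_2^2$. Set
$$g=x_1,\qquad h=x_1^{-1}x_2,\qquad z=x_2^3=(gh)^3 .$$
Then $ghg=x_2x_1=x_1^{-1}x_2^2=hgh$. Consequently
$$p^2=g^3,\qquad (x_1x_2)^2=z,\qquad g,h\text{ braid},\qquad z\text{ commutes with }g\text{ and }h.\tag{6}$$

### 5.1. The alternating group

Let $H=H_n(h)$ and put $a=x_0x_1^{-1}x_0$. We use the notation $a_i,t_j$ of Section 3. By (1), the third relator is
$$V_N(a,t)=\begin{cases}(a_0a_1)^{-1}t,&N=3,\\[2pt] [a_{-2},a_0]\,V_{N-1}(a_1,t_1),&N\ge4.\end{cases}\tag{7}$$

**Step 1: $H$ surjects onto $A_n$.** Send
$$x\mapsto\xi_0,\qquad t\mapsto\tau_0\cdots\tau_{N-2}=(\alpha\ \beta)^{N-1}(0\ 1\ \cdots\ N{-}1).$$
Since $\eta=(-1)^{N-1}$, we have $x_i\mapsto\xi_i$ for $0\le i\le N-1$. These 3-cycles generate $A_n$.

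The images of $p$ and $h$ are $(\alpha\ 0)(\beta\ 1)$ and $(\beta\ 2\ 1)$. So the first two relations, $p^2=x_1^3$ and $php^{-1}=h^2$, hold. The image of $(a,t)$ is the image of $(\sigma_0,M)$ under the homomorphism $B_N\to A_n$ given by $\sigma_i\mapsto\tau_i$. The third relation therefore holds, directly from (7) if $N=3$, and by (7) and Proposition 4 if $N\ge4$.

It remains to show that $|H|\le|A_n|$.

**Step 2: the first two relations give a homomorphism $A_5\to H$.** By (6) and the second relation,
$$g^3hg^{-3}=p^2hp^{-2}=h^4 .$$
Lemma 2 gives $g^3=h^3=1$. Hence $x_i^3=1$ for all $i$. By (6), $(x_0x_1)^2=(x_1x_2)^2=1$. Also
$$(x_0x_2)^2=(ph)^2=(php^{-1})h=h^3=1 .$$
Carmichael's presentation now gives a homomorphism $f\colon A_5\to H$ with $f(\xi_i)=x_i$ for $i=0,1,2$.

We have $a_0=f(\tau_0)$ and $a_1=(x_1x_2^{-1}x_1)^\eta=f(\tau_1)$. Computing in $A_5$, we find that $a_0,a_1$ braid and that
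$$a_0^2=(x_0a_0)^3=1,\qquad a_0x_0a_0^{-1}=x_1^{-1},\qquad a_1x_0a_1^{-1}=x_0^{-1}.\tag{8}$$
It follows that
$$t_1x_0t_1^{-1}=a_0^{-1}x_1^\eta a_0=x_0^{-\eta}.\tag{9}$$

If $N=3$, then $t=a_0a_1$ by (7), so $f$ is onto and we are done. Assume from now on that $N\ge4$.

**Step 3: the pair $(a,t)$ is 2-good.** By (3), (8) and (9), the element $V_{N-1}(a_1,t_1)$ conjugates $x_0$ to $x_0^e$, where
$$e=(-1)^{2-N}\cdot(-\eta)=1 .$$
By (7), the commutator $[a_{-2},a_0]$ therefore centralizes $x_0$.

Since $\tau_0$ inverts $\xi_2$, the element $a_0$ inverts $x_2$. Conjugating by $t^{-2}$ shows that $a_{-2}$ inverts $x_0$. By Lemma 1(1), $a_{-2}$ also inverts $a_0^{-1}x_0a_0=x_1^{-1}$. Hence
$$a_{-2}\,a_0\,a_{-2}^{-1}=x_0^{-1}x_1x_0^{-1}=a_0^{-1}=a_0 .$$
So the pair is 2-good, and (7) now gives $V_{N-1}(a_1,t_1)=1$.

**Step 4: Moore's relations hold.** By Proposition 4, the involutions $a_0,\dots,a_{N-2}$ satisfy the Artin relations, and $t=a_0\cdots a_{N-2}$. For $1\le i\le N-3$ we get
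$$t_1a_it_1^{-1}=a_0^{-1}a_{i+1}a_0=a_{i+1}.$$
Since $a_1$ inverts $x_0$ and $t_1$ conjugates $x_0$ to $x_0^{\pm1}$, each of $a_1,\dots,a_{N-2}$ inverts $x_0$. That is, $(x_0a_i)^2=1$ for $1\le i\le N-2$.

Together with (8), this shows that the elements
$$y_1=x_0,\qquad y_{i+2}=a_i\quad(0\le i\le N-2)$$
satisfy Moore's relations. They generate $H$, because $t$ is a product of them. Thus $|H|\le|A_n|$, and Step 1 gives $H\cong A_n$.

### 5.2. The double cover

Let $w=x_1^{-1}x_2^{-2}=hz^{-1}$ and $\widetilde H=H_n(w)$. Put $v=gz^{-1}$.

**An upper bound on the order.** By (6), the elements $v,w$ braid, and
$$v^3wv^{-3}=g^3wg^{-3}=p^2wp^{-2}=w^4 .$$
Lemma 2 gives $v^3=w^3=1$. The braid relation then yields
$$(vw)^3=(vw^2)^2=(vw^{-1})^2,\qquad (wv)^3=(wv^2)^2=(wv^{-1})^2 .$$
The left sides are equal and the right sides are mutually inverse, so $(vw)^6=1$. Since $(vw)^3=(gh)^3z^{-6}=z^{-5}$, we obtain $z^{10}=1$.

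The equation $v^3=1$ says that $x_1^3=z^3$. Hence
$$t^{-1}zt=x_1^{3\eta}=z^{3\eta}.$$
So the finite cyclic group $Z=\langle z\rangle$ is normalized by $t$. It is also centralized by $x_2$, and is therefore normal in $\widetilde H$. Its centralizer is a normal subgroup containing $x_2$, and hence containing $x$.

The normal closure of $x$ is all of $\widetilde H$, because the third relator has exponent sum $1$ in $t$. Thus $Z$ is central, and $z=z^{3\eta}$. This gives $z^4=1$, and so $z^2=1$.

Modulo $Z$ we have $w=h$. So $\widetilde H/Z$ is a quotient of $H\cong A_n$, and $|\widetilde H|\le2|A_n|$.

**A surjection onto $2.A_n$.** Let $\omega$ be the central involution of $2.A_n$. In this group, products of two disjoint transpositions lift to elements of order 4 [Sc].

Take for $x$ the lift of $\xi_0$ of order 6, and for $t$ either lift of $\tau_0\cdots\tau_{N-2}$. Then $x_i^3=\omega=p^2$, so the first relation holds, and hence so does (6).

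By (6), $h$ is conjugate to $g$, so $h^3=\omega$ and $w=h\omega$ has order 3. The elements $pwp^{-1}$ and $w^2$ are lifts of order 3 of the same permutation, so they are equal. This is the second relation.

By Step 1, the third relator evaluates to $1$ or $\omega$. Replacing $t$ by $t\omega$ leaves every $x_i$ unchanged and, by (3), multiplies this value by $\omega$. So one of the two choices of $t$ satisfies all three relations.

Finally, $\langle x,t\rangle$ maps onto $A_n$ and contains $x^3=\omega$, so it is all of $2.A_n$. Therefore $\widetilde H\cong2.A_n$. ∎

## 6. Proofs of the corollaries

**Proof of Corollary C.** For $n\ge4$, the groups $S_n$ and $A_n$ are noncyclic and have nontrivial multiplier. Schur's inequality therefore gives $|R|\ge|X|+1\ge3$. Theorems A and B attain equality for $n\ge5$. For $n=4$, use the classical presentations
$$S_4=\langle a,b\mid a^2,b^3,(ab)^4\rangle,\qquad A_4=\langle a,b\mid a^2,b^3,(ab)^3\rangle .$$
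The remaining groups are cyclic, except for $S_3=\langle a,b\mid a^2=1,\ aba^{-1}=b^2\rangle$. Each has a presentation with equally many generators and relations, and so is efficient. ∎

**Proof of Corollary D.** We use two reductions.

- By Theorem A, generators $c_1,\dots,c_m$ with $m\ge4$, together with their Artin relations, can be replaced by two generators and three relations.
- Given the Artin relations, $\langle c_i,\dots,c_j\rangle$ is generated by $c_i$ and $c_i\cdots c_j$. So two relations suffice to say that a given element commutes with all of $c_i,\dots,c_j$.

*Orientable surfaces.* For $g\ge3$, Wajnryb's presentation for $\Sigma_{g,1}$ ([Wa]; see [Ko, §6]) has generators $b,c_1,\dots,c_{2g}$. Its relations are the Artin relations among the $c_i$, the relations $[b,c_i]=1$ for $i\ne4$, and three others.

Apply the reductions, reading the chain in reverse order. We get a presentation on $b$, $a=c_{2g}$ and $t=c_{2g}\cdots c_1$ with $3+4+3=10$ relations. Korkmaz [Ko, §3] proved that $b$ and $t$ generate the group. So we may add a relation expressing $a$ in terms of them and use it to eliminate $a$, which leaves 10 relations. The closed surface requires one further relation [Wa].

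*Nonorientable surfaces.* Use the presentation for $N_{g,1}$ in [St, Theorem 3.1], with its labels. When $g$ is even, first eliminate the auxiliary generators $b_i$ by their defining relations (A7) and (A8). The generators are then $a_1,\dots,a_{g-1},b,y$. The reductions leave four generators and the following relations.

| Relations in [St] | Number after reduction |
|---|---|
| Artin relations (A1), (A2) | 3 |
| (A3): $[b,a_i]=1$ for $i\neq4$ | at most 4 |
| (C1′): $[y,a_i]=1$ for $i\ge3$ | 2 |
| (A4), (A5), (A6), (A9) | at most 4 |
| (B1′), (B2′), (C2′), (C4′), (C6′), (C7′), (C8′) | at most 7 |

The total is at most 20. The closed surface requires three further relations [PS], one of which is redundant by [St, Corollary 3.4]. ∎
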